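\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\dlog}{{\rm dlog}\,}
\newcommand{\gr}{{\rm gr}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\title[Lifting Frobenius]{Liftability of the Frobenius morphism of a K3 surface to characteristic zero}
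\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every power of the Frobenius morphism of an elliptic K3 surface in characteristic $p\ge 3$ lifts to a dominant rational map between K3 surfaces in characteristic $0$ (Theorem~\ref{thm:elliptic}). For an arbitrary K3 surface $X$ and infinitely many $g$, we show that the Frobenius of the Hilbert scheme $X^{[g]}$ lifts birationally to a rational map between hyperk\"ahler varieties (Theorem~\ref{thm:moduli}). Both results come from a noncommutative lift of Frobenius. On every projective model of $X$, after a finite extension of the base, the algebra $F_*\sO$ deforms to an Azumaya algebra of degree $p$ (Theorem~\ref{thm:algebra}).
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $k$ be an algebraically closed field of characteristic $p\ge 3$, and let $X$ be a K3 surface over $k$. The surface lifts to characteristic $0$ by \cite{Del81}, but its maps need not. Esnault and Oguiso \cite{EO15} use lifts of Picard number one to remove essentially all automorphisms. They also exhibit automorphisms of supersingular K3 surfaces which survive on no projective lift. This article studies the same problem for the map which every $X$ possesses, the relative Frobenius $F:X'\to X$. Here $X'$ is the inverse Frobenius twist of $X$.

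At first sight $F$ is the worst possible candidate. A dominant morphism of K3 surfaces in characteristic $0$ is an isomorphism, so $F$ never lifts to a morphism. The Frobenius endomorphism of $X$ does not even lift modulo $p^2$ (\cite{Xin13}), and such lifts are expected to exist only for varieties built from toric and ordinary abelian ones (\cite{AWZ21}). For a variety with ample canonical class, it does not help to allow points of indeterminacy, as one sees by comparing canonical volumes. We show that for K3 surfaces it changes the answer.

\medskip

The main results are Theorems~\ref{thm:algebra}, \ref{thm:moduli} and \ref{thm:elliptic}. We state them here in a simpler form, and refer to Section~\ref{sec:notations} for the terminology. The base $R$ is a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic $0$.

\begin{theorem}\label{IntroThm1}
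Assume that $X$ has an elliptic fibration, with or without a section. Then for every $n\ge 1$ there is a dominant rational map of degree $p^{2n}$ between projective K3 surfaces in characteristic $0$, both with good reduction, whose reduction is the $n$-th Frobenius morphism with target $X$.
\end{theorem}

There is no condition on the height. For $p\ge5$ the theorem applies to all K3 surfaces of Picard number at least $5$, hence to all supersingular ones. Thus the surfaces which carry the non-liftable automorphisms of \cite{EO15} have liftable Frobenius. Moreover, the target may be \emph{any} projective lift of $X$ to which the fibration extends. So the theorem applies to all but finitely many reductions of a given elliptic K3 surface over a number field. For a Kummer surface one can lift the Frobenius isogeny of the abelian surface. We know of no earlier lifts beyond those derived from abelian surfaces.

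\medskip

Our second result needs no fibration and holds on every projective model. This includes the models of Picard number one used in \cite{EO15}.

\begin{theorem}\label{IntroThm2}
Let $X_R\to\Spec R$ be a projective model of $X$. For infinitely many $g$, after a finite extension of $R$, there are a hyperk\"ahler variety $Y_K$ with good reduction and a rational map $Y_K\dashrightarrow X_K^{[g]}$ of degree $p^{2g}$ whose reduction is birational to the Frobenius of $X^{[g]}$.
\end{theorem}

Both theorems are deduced from the following one. It says that Frobenius always lifts as a finite flat cover, provided the cover is allowed to be noncommutative.

\begin{theorem}\label{IntroThm3}
Let $X_R\to\Spec R$ be a projective model of $X$. After a finite extension of $R$, there is a locally free $\sO_{X_R}$-algebra $\sA$ such that $\sA\otimes_Rk\simeq F_*\sO_{X'}$ and $\sA\otimes_RK$ is an Azumaya algebra of degree $p$.
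\end{theorem}

The proof uses no obstruction theory. We start in characteristic $0$ with the endomorphism algebra of a spherical twisted bundle of rank $p$, chosen so that its Brauer class does not extend over the special fibre. As $X$ has no global $1$-form, a maximal order in this algebra reduces to a subalgebra of $F_*\sO_{X'}$. The two algebras have the same Hilbert polynomial, so they are equal. The source $Y$ of our rational maps is then a moduli space of $\sA$-modules supported on curves, and the map is the determinant.

\medskip

Let us indicate the closest earlier work. The local prototype of $\sA$ is the quantum torus at a $p$-th root of unity. In equal characteristic, deformations of this kind are the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BeKa08}, and our use of $\sA$-modules on curves is modelled on the $p$-curvature of $D$-modules (see \cite{BeBr07}). The idea of controlling wild Brauer classes by differential forms on the special fibre is due to Kato \cite{Ka89}, and was developed by Bright and Newton \cite{BN23}. The existence of wild classes over $p$-adic fields is proved in much greater generality by Ambrosi, Newton and Pagano \cite{ANP25}. We give a direct proof of the case we need. Over $\bar K$, the maps of Theorem~\ref{IntroThm1} are composed of the classical multiplication maps between torsors under an elliptic curve (see e.g. \cite[Lem.~4.4]{Ma10}). Such maps are also the tool in Zou's recent work on unirationality \cite{Zou26}. What is new here is the choice of the torsor, the good reduction of its total space, and the identification of the reduced map with Frobenius.

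We do not obtain self-maps, as source and target are lifted independently. Nor do we decide whether Theorem~\ref{IntroThm1} holds without an elliptic fibration (see Remarks~\ref{rmk:final}).

We prove Theorems~\ref{IntroThm3}, \ref{IntroThm2} and \ref{IntroThm1} in Sections~\ref{sec:algebra}, \ref{sec:moduli} and \ref{sec:elliptic} respectively.

\section{Lifting the Frobenius of K3 surfaces: notations and formulation of the problem}\label{sec:notations}

Throughout, $p\ge3$, and $X$ is a K3 surface over $k$.

\subsection{Models}
Let $R$ and $K$ be as in the introduction, and let $\pi$ be a uniformizer. A \emph{model} of a smooth projective $k$-variety $V$ is a smooth projective $R$-scheme $V_R$ with special fibre $V$. To \emph{enlarge} $R$ is to replace it by its integral closure in a finite extension of $K$. If $X_R$ is a model of $X$, then the relative Hilbert scheme of $g$ points $X_R^{[g]}$ is a model of $X^{[g]}$.

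\subsection{Frobenius}
For a $k$-variety $V$, let $V'$ be its base change by the inverse of the Frobenius of $k$, and let $F:V'\to V$ be the relative Frobenius. We also use a prime for the twists of subvarieties and of divisor classes. Iterating gives $F^n:V^{(-n)}\to V$. On $X$ one has $F^*H=pH'$ for every divisor class $H$, and $F_*[C']=p[C]$ for every curve $C$.

If $C$ is a smooth projective curve, then $F_*\sO_{C'}/\sO_C$ has rank $p-1$ and carries a perfect alternating form with values in $\omega_C$ (\cite[\S4.1]{Ra82}). Taking the Pfaffian gives
\begin{equation}\label{eq:det}
\det F_*\sO_{C'}\simeq\omega_C^{\otimes (p-1)/2}.
\end{equation}

\subsection{Reductions of rational maps}
Let $Y_R$, $V_R$ be models and let $\varphi:Y_K\dashrightarrow V_K$ be a rational map. As $Y_R$ is normal and $V_R$ is proper, $\varphi$ extends to the generic point of the special fibre $Y$. The induced rational map $\bar\varphi:Y\dashrightarrow V$ is the \emph{reduction} of $\varphi$. Dominant reductions are compatible with composition. The problem is to find $\varphi$ with $\bar\varphi=F^n$.

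\subsection{K3 surfaces}
We use that $H^0(X,\Omega^1_X)=0$, and hence $h^1(X,\Omega_X^1)=20$ (\cite{RS76}, see also \cite[Ch.~9]{Huy16}). An \emph{elliptic fibration} is a morphism to $\P^1$ whose general fibre is a smooth connected curve of genus one. Its fibre class is primitive (\cite[Ch.~2, Rem.~3.13]{Huy16}).

Given a model $X_R$, we choose a countable algebraically closed subfield $K_0\subset\bar K$ over which $X_{\bar K}$ is defined, and an embedding $K_0\subset\C$. This identifies $H^2(X_{\bar K},\mu_p)$ with $\Lambda/p\Lambda$, where $\Lambda$ is the K3 lattice. The sublattice $\Pic(X_{\bar K})\subset\Lambda$ is primitive.

\section{Wild Brauer classes on K3 surfaces}\label{sec:wild}

In this section $K$ contains a primitive $p$-th root of unity, which we use to identify the sheaves $\mu_p^{\otimes q}$ with $\Z/p$. Let $V_R$ be a model of a surface $V$, with inclusions $i:V\to V_R$ and $j:V_K\to V_R$. Set
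$$\Psi=i^*Rj_*\Z/p,\qquad M^q={\mathcal H}^q(\Psi),\qquad e'=p\cdot{\rm ord}_\pi(p)/(p-1).$$
By proper base change, $H^n(V_K,\Z/p)=H^n(V,\Psi)$. We write $B^q\subset\Omega_V^q$ for the exact forms and $\Omega^q_{\log}\subset \Omega^q_V$ for the logarithmic ones.

\begin{theorem}[{Bloch--Kato \cite[Thm.~1.4, Cor.~1.4.1]{BK86}}]\label{thm:BK}
The sheaf $M^q=U^0$ is locally generated by symbols. For $m\ge1$, let $U^m$ be the subsheaf locally generated by the symbols with first entry in $1+\pi^m\sO$. Then $U^{e'}=0$, and for $m<e'$ one has
$$\gr^m M^q\simeq\begin{cases}
\Omega^q_{\log}\oplus\Omega^{q-1}_{\log}& \text{if } m=0,\\
\Omega_V^{q-1}&\text{if } p\nmid m,\\
B^q\oplus B^{q-1}&\text{if } m>0,\ p\mid m.
\end{cases}$$
For units $x_a$, the symbols $\{x_1,\dots,x_q\}$ and $\{x_1,\dots,x_{q-1},\pi\}$ have classes $(\bigwedge_a\dlog\bar x_a,0)$ and $(0,\bigwedge_a\dlog\bar x_a)$ in $\gr^0$. For $q=2$, $m>0$ divisible by $p$ and $y$ a unit, the class of $\{1+\pi^mx,y\}$ in $\gr^m$ is $(d(\bar x\,\dlog\bar y),0)$.
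\end{theorem}

The graded pieces with $m<e'$ have the same description for the Galois cohomology of any complete discretely valued field of mixed characteristic $(0,p)$, the forms being taken on its residue field (\cite[\S\S4,5]{BK86}).

\begin{definition}
A class in $H^2(V_K,\Z/p)$ is \emph{wild} if its image in $H^0(V,M^2)$ is non-zero, and \emph{tame} otherwise.
\end{definition}

As $V_R$ is regular, the image depends only on the associated Brauer class. In particular, classes of line bundles are tame. Tame classes stay tame under pull-back by a morphism of models and when $R$ is enlarged.

The field $K$ has cohomological dimension at most $1$, and $H^1(X_{\bar K},\Z/p)=0$. So $H^2(X_K,\Z/p)$ is the Galois invariant part of $H^2(X_{\bar K},\Z/p)$. Let
$$T\subset H^2(X_{\bar K},\Z/p)$$
be the subgroup of classes which become defined and tame after enlarging $R$. A class outside $T$ is wild over every finite extension over which it is defined.

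\begin{proposition}\label{prop:exist}
For every model $X_R$ of $X$, the subgroup $T$ is proper.
\end{proposition}

\begin{proof}
Assume the contrary, and enlarge $R$ so that all classes are defined and tame. Let $V_R$ be the blow-up of $X_R$ along a section, and let $\epsilon\in H^2(V_K,\Z/p)$ be the class of the exceptional divisor. Then $H^2(V_K,\Z/p)=H^2(V_{\bar K},\Z/p)$ has dimension $23$ and consists of tame classes, while $h^1(V,\Omega^1_V)=21$. Since $H^3(V_{\bar K},\Z/p)=0$, we have $H^4(V_K,\Z/p)=H^4(V_{\bar K},\Z/p)\simeq\Z/p$.

By Theorem~\ref{thm:BK}, $M^q=0$ for $q\ge4$. Let $\delta:M^1\to\Omega^1_V$ be the first component of the projection to $\gr^0M^1$. Let $\partial:M^3\to\Omega_V^2$ be the second component of the projection to $\gr^0M^3$. As $p$ is odd, $\{\pi,\pi\}=0$. Therefore
\begin{equation}\label{eq:residue}
\partial\{a,b,\pi\}=\delta(a)\wedge\delta(b)
\end{equation}
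for all local sections $a,b$ of $M^1$. Consider the additive map
$$t:H^4(V_K,\Z/p)\xrightarrow{\ \cup\{\pi\}\ }H^5(V,\Psi)\to H^2(V,M^3)\xrightarrow{\ \partial\ }H^2(V,\Omega^2_V)=k.$$
A tame class $\xi$ comes from a unique element of $H^2(V,\tau_{\le1}\Psi)$. So it has an image in $H^1(V,M^1)$, and an image $\delta(\xi)\in H^1(V,\Omega_V^1)$. The product $(\tau_{\le1}\Psi)^{\otimes3}\to\Psi\to M^3[-3]$ factors through $(M^1[-1])^{\otimes 3}$. Hence \eqref{eq:residue} gives
\begin{equation}\label{eq:cup}
t(\xi\cup\xi')=\pm\,\delta(\xi)\cup\delta(\xi'),
\end{equation}
with a sign independent of $\xi$ and $\xi'$.

Up to sign, $\delta(\epsilon)$ is the Hodge Chern class of a curve of self-intersection $-1$. Thus $t(\epsilon\cup\epsilon)\ne0$, and $t$ is injective. The Gram matrix of a basis of $H^2(V_K,\Z/p)$ is invertible of size $23$. By \eqref{eq:cup}, a non-zero multiple of it is the Gram matrix of $23$ vectors in a $k$-vector space of dimension $21$. This is a contradiction.
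\end{proof}

Let $\sF$ be the completion of the function field of $X_K$ for the valuation defined by the special fibre. It has uniformizer $\pi$ and residue field $\kappa=k(X)$.

\begin{proposition}\label{prop:division}
Let $\sA_K$ be an Azumaya algebra of degree $p$ on $X_K$ whose class in $H^2(X_K,\Z/p)$ is wild. Then $D=\sA_K\otimes\sF$ is a division algebra, and its maximal order $\sO_D$ satisfies
$$\sO_D/\pi\sO_D\simeq\kappa^{1/p}=k(X').$$
\end{proposition}

\begin{proof}
Let $s\ne0$ be the image of the class in $H^0(X,M^2)$, and let $m<e'$ be maximal with $s\in H^0(X,U^m)$. The sheaves $\Omega^1_X$, $\Omega^1_{\log}$ and $B^1$ have no non-zero global sections. By Theorem~\ref{thm:BK}, $m$ is therefore divisible by $p$, possibly zero, and the class of $s$ in $\gr^m$ is $(\omega,0)$ with $\omega$ a non-zero global $2$-form.

Let $\sF_1$ be the completed maximal unramified extension of $\sF$, and let $\sF_2/\sF_1$ be totally ramified of degree $p$. We claim that
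\begin{equation}\label{eq:nonsplit}
D\otimes_\sF\sF_2\ \text{ is not split.}
\end{equation}
Write $\pi=u\varpi^p$, with $\varpi$ a uniformizer of $\sF_2$ and $u$ a unit. Restriction from $\sF_1$ to $\sF_2$ maps $U^{m+1}$ into $U^{pm+1}$. If $m=0$, then modulo $U^1$ the class of $D\otimes\sF_1$ is a sum of symbols of units. Its image in $\gr^0$ over $\sF_2$ is still $(\omega,0)$. If $m>0$, then modulo $U^{m+1}$ the class is a sum $\sum\{1+\pi^mx_a,y_a\}$ with $\sum d(\bar x_a\,\dlog\bar y_a)=\omega$. Its image in $\gr^{pm}$ over $\sF_2$ is $(\bar u^m\omega,0)$, because $\bar u^m$ is a $p$-th power. Here $pm<pe'$, so this graded piece is in the range of Theorem~\ref{thm:BK}. In both cases the image is non-zero, which proves \eqref{eq:nonsplit}.

In particular $D$ is not split. Being of prime degree, it is a division algebra, and the valuation extends to it. If $\pi$ were not a uniformizer of $D$, then a uniformizer would generate a totally ramified subfield of degree $p$. Such a subfield splits $D$, contrary to \eqref{eq:nonsplit}. So $\bar D=\sO_D/\pi\sO_D$ is a division algebra of dimension $p^2$ over $\kappa$.

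The dimension of $\bar D$ over its centre is a square, so $\bar D$ is either central over $\kappa$ or commutative. In the first case $\sO_D$ is an Azumaya algebra and $\sF_1$ splits $D$, contrary to \eqref{eq:nonsplit}. Thus $\bar D$ is a field.

Every element of $\sO_D$ satisfies its reduced characteristic polynomial, which is integral of degree $p$. Hence $\bar D/\kappa$ is not a simple extension. By the primitive element theorem, its separable degree is neither $p$ nor $p^2$. So $\bar D/\kappa$ is purely inseparable and all its elements have degree at most $p$, that is, $\bar D\subset\kappa^{1/p}$. Both fields have degree $p^2$ over $\kappa$.
\end{proof}

\section{Lifting Frobenius to an Azumaya algebra}\label{sec:algebra}

\begin{theorem}\label{thm:algebra}
Let $X_R$ be a model of $X$, and let $L\in\Pic(X_R)$ be not divisible by $p$ in $\Pic(X_{\bar K})$. After enlarging $R$, there is a locally free $\sO_{X_R}$-algebra $\sA$ such that
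\begin{itemize}
\item[1)] $\sA\otimes_Rk\simeq F_*\sO_{X'}$ as $\sO_X$-algebras;
\item[2)] $\sA_K$ is an Azumaya algebra of degree $p$;
\item[3)] every smooth connected curve in $|L_{\bar K}|$ carries a vector bundle of rank $p$ and Euler characteristic $1$ which is an $\sA_{\bar K}$-module.
\end{itemize}
\end{theorem}

After enlarging $R$, every line bundle on $X_{\bar K}$ extends to $X_R$. So $L$ exists, and Theorem~\ref{IntroThm3} follows. For the proof we need two lemmas.

\begin{lemma}\label{lem:count}
There is $\xi\in\Lambda/p\Lambda$ with $\xi\notin T$, $\xi^2=-2$ and $\xi\cdot L=-1$.
\end{lemma}

\begin{proof}
Consider a quadratic polynomial on $\F_p^n$ whose quadratic part has rank $r$. By the usual estimate for Gauss sums, its number of zeroes differs from $p^{n-1}$ by at most $p^{n-r/2}$.

The equation $\xi\cdot L=-1$ defines an affine space of dimension $21$, on which $\xi^2+2$ has $r\ge20$. So the two equations have at least $p^{20}-p^{11}$ solutions. By Proposition~\ref{prop:exist}, $T$ lies in a linear hyperplane. This hyperplane meets the affine space in the empty set, or in an affine space of dimension $20$ on which $r\ge18$. So it contains at most $p^{19}+p^{11}<p^{20}-p^{11}$ solutions.
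\end{proof}

\begin{lemma}\label{lem:spherical}
For $\xi$ as in Lemma~\ref{lem:count}, there is an Azumaya algebra $\sA_{\bar K}$ of degree $p$ on $X_{\bar K}$ with $\chi(\sA_{\bar K})=2$, which satisfies 3), and whose Brauer class is, up to sign, the image of $\xi$.
\end{lemma}

\begin{proof}
Let $\sA$ be an Azumaya algebra of degree $p$ and $C\in|L|$ a smooth connected curve. By Tsen's theorem $\sA|_C={\mathcal E}nd(W)$, and the $\sA|_C$-modules which are bundles of rank $p$ are the twists of $W$ by line bundles. Their Euler characteristics fill a residue class modulo $p$. This class is determined by the pairing of $L$ with the class of $\sA$ in $H^2(\mu_p)$. Hence all the required properties are constant in connected families of Azumaya algebras. By spreading out over $K_0$ and specializing, it is enough to construct the algebra on $X_\C$.

Lift $\xi$ to $\Lambda$ and write $\xi^2=-2+2ps$ with $s\in\Z$. Let $\alpha$ be the Brauer class defined by $B=\xi/p$. It has order $p$, because $T$ contains the classes of line bundles. An $\alpha$-twisted sheaf $E$ has a Mukai vector $v(E)\in\Z\oplus\Lambda\oplus\Z$, and $\chi(E,E')=-\langle v(E),v(E')\rangle$, where
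$$\langle(r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-r's$$
(\cite{HS05}). By Yoshioka \cite[Thm.~3.16]{Yo06}, every primitive $v=(r,c,s)$ with $r>0$, $v^2\ge-2$ and $c-rB\in\Pic(X_\C)\otimes\Q$ is the Mukai vector of a torsion free $\alpha$-twisted sheaf. Let $E$ be such a sheaf for $v=(p,\xi,s)$, which has $v^2=-2$.

The double dual $E^{\vee\vee}$ has rank equal to the order of $\alpha$, so it is simple. Therefore $v(E^{\vee\vee})^2\ge-2$. On the other hand $v(E^{\vee\vee})^2=-2-2p\ell$, where $\ell$ is the length of $E^{\vee\vee}/E$. So $E$ is locally free. We take $\sA={\mathcal E}nd(E)^{\rm op}$, for which $\chi(\sA)=-v^2=2$.

A smooth connected $C\in|L|$ carries $\alpha$-twisted line bundles $\sL$ with $v(\sL)=(0,L,s')$ for every $s'\in\Z$. The $\sA$-module ${\mathcal H}om(E,\sL)$ is a bundle of rank $p$ on $C$, with Euler characteristic $ps'-\xi\cdot L$. This equals $1$ for a suitable $s'$.
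\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Enlarge $R$ so that $K$ contains the $p$-th roots of unity and the algebra of Lemma~\ref{lem:spherical} descends to an algebra $\sA_K$ on $X_K$. Its class lies outside $T$, so it is wild. Let $\sO_D\subset D$ be as in Proposition~\ref{prop:division}. Define $\sA\subset j_*\sA_K$ to be the subalgebra of sections whose image in $D$ lies in $\sO_D$.

This is a quasi-coherent $R$-flat sheaf with generic fibre $\sA_K$. Let $\sN\subset j_*\sA_K$ be a coherent reflexive extension of $\sA_K$. A section of $j_*\sA_K$ lies in $\sN$ as soon as it does so at the generic point of $X$. Hence $\sA\subset\pi^{-a}\sN$ for some $a$, and $\sA$ is coherent.

By definition, $\sA/\pi\sA$ injects into the constant sheaf $\sO_D/\pi\sO_D=k(X')$. It is finite over $\sO_X$, so it lies in the integral closure:
\begin{equation}\label{eq:incl}
\sA\otimes_Rk\subset F_*\sO_{X'}.
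\end{equation}
Let $H$ be ample on $X_R$. The bundle $\sA_K$ is self-dual of rank $p^2$, with Euler characteristic $2$. By flatness and Riemann--Roch,
$$\chi(X,\sA\otimes_Rk\otimes H^{\otimes m})=\tfrac12p^2m^2(H^2)+2=\chi(X',F^*H^{\otimes m})$$
for all $m$. So the cokernel of \eqref{eq:incl} has Hilbert polynomial zero, and \eqref{eq:incl} is an equality. Finally, $\sA$ is $R$-flat with locally free special fibre, hence locally free.
\end{proof}

\section{Lifting the Frobenius of Hilbert schemes of points}\label{sec:moduli}

We consider a model $X_R$ with a line bundle $L$, in one of two situations.
\begin{itemize}
\item[(a)] $L$ is not divisible by $p$ in $\Pic(X_{\bar K})$, and $L_k$ is very ample. We set $(L^2)=2g-2$, $q=1$ and $\ell=L_k$.
\item[(b)] $L=h^*\sO(1)$ for a morphism $h:X_R\to\P^1_R$. Here $h_K$ is an elliptic fibration, and $h_k$ is an elliptic fibration with fibre class $\ell$, followed by a purely inseparable map $\P^1\to\P^1$ of degree $q\ge1$. We set $g=1$.
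\end{itemize}
In both cases $L_k=q\ell$, the general members of $|L_{\bar K}|=\P^g$ and of $|\ell|$ are smooth connected curves of genus $g$, and Theorem~\ref{thm:algebra} applies to $L$.

\begin{theorem}\label{thm:moduli}
In situation (a) or (b), after enlarging $R$, there are a smooth projective $R$-scheme $Y_R$ with special fibre $Y$, a birational map $b:Y\dashrightarrow X'^{[g]}$, and a dominant rational map $\varphi:Y_K\dashrightarrow X_K^{[g]}$ such that
\begin{itemize}
\item[1)] $\varphi$ has degree $p^{2g}$ and $\bar\varphi=F\circ b$;
\item[2)] $Y_{\bar K}$ is a hyperk\"ahler variety of dimension $2g$;
\item[3)] in situation (b), the map $b:Y\to X'$ is an isomorphism.
\end{itemize}
\end{theorem}

After enlarging $R$, every model has an ample line bundle which is primitive on $X_{\bar K}$. Its large multiples of order prime to $p$ satisfy (a). So Theorem~\ref{IntroThm2} follows. The rest of this section proves Theorem~\ref{thm:moduli}.

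\subsection{The moduli space}\label{ss:moduli}
Fix $\sA$ as in Theorem~\ref{thm:algebra} and an ample $H$ on $X_R$. Let $M\to\Spec R$ be the moduli space of semistable $\sA$-modules with Hilbert polynomial $p(L\cdot H)m+1$. Since the constant term is $1$, all these modules are stable. By the theorem of Simpson and Langer \cite[Thm.~1.1]{La14}, applied to the filtered algebra $\sO\subset\sA$, the scheme $M$ is quasi-projective and universally corepresents the functor of such modules.

Over a discrete valuation ring, a stable module on the generic fibre extends to a flat family with stable special fibre. This is Langton's theorem. Its proof (\cite[Thm.~2.B.1]{HL10}) applies unchanged, with $\sA$-submodules in place of subsheaves. Hence $M$ is projective over $R$.

By Theorem~\ref{thm:algebra} 1), the $\sA\otimes k$-modules are the sheaves $F_*\sG$ with $\sG$ on $X'$. So $M_k$ is a moduli space of $F^*H$-stable sheaves on the K3 surface $X'$. By Mukai \cite{Mu84}, it is smooth and symplectic, of dimension $c_1(\sG)^2+2$ at $\sG$.

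Let $U\subset M_k$ be the open set of sheaves $\sG$ with $c_1(\sG)=q\ell'$ whose support is a smooth connected member $C'$ of $|\ell'|$. It has dimension $2g$.

In situation (a), $\sG$ is a line bundle of degree $g$ on $C'$. A general such bundle has a unique effective divisor $Z'$, and $C'$ is the only member of $|\ell'|$ through $Z'$.

In situation (b), a local parameter on the base acts by a scalar on $\sG$, as $\sG$ is simple. So $\sG$ is a stable bundle of rank $q$ and degree $1$ on $C'$. By Atiyah \cite{At57}, $\sG$ is recovered from $\det\sG=\sO(Z')$ by $q-1$ successive non-split extensions by $\sO_{C'}$. This construction and the determinant both work in families.

Thus in both cases $U$ is irreducible, and
$$b:\sG\longmapsto Z',\qquad \det\sG\simeq\sO_{C'}(Z'),$$
is a birational map to $X'^{[g]}$. The closure $Y$ of $U$ is a connected component of $M_k$. As $R$ is complete, $Y$ is the special fibre of a connected component $Y_R$ of $M$. In situation (b), $Y$ is a smooth projective surface with trivial canonical bundle, so $b$ is an isomorphism. This proves 3).

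\subsection{Good reduction}
Let $N\subset M_{\bar K}$ be the constructible set of modules which are bundles of rank $p$ on a smooth connected member of $|L_{\bar K}|$. Such a module is automatically stable, as all its non-zero submodules have rank $p$. By Theorem~\ref{thm:algebra} 3) and Morita equivalence, the fibre of $N$ over each such curve is a torsor under its Jacobian.

\begin{lemma}\label{lem:smooth}
The scheme $Y_R$ is smooth over $R$, and $N\cap Y_{\bar K}$ is dense in $Y_{\bar K}$.
\end{lemma}

\begin{proof}
Consider the members $\sC$ of $|L|$, over finite extensions of $R$, which have smooth connected generic fibre and special fibre $qC$ with $C\in|\ell|$ smooth and connected. Their generic fibres are Zariski dense in $|L_{\bar K}|$. In situation (a) this holds because $H^1(X,L_k)=0$. In situation (b) one takes fibres of $h$.

Let $\sM_K\in N$ be supported on such a curve, and let $\sM$ be its flat extension with stable special fibre $F_*\sG$. By flatness $\sM$ is an $\sO_\sC$-module, and $c_1(F_*\sG)=pL_k=pq[C]$. Hence $\sG$ has support $C'$ and $c_1(\sG)=q\ell'$. So $\sG\in U$ and $\sM_K\in Y_{\bar K}$. Thus $Y_{\bar K}$ contains the $g$-dimensional fibres of $N$ over a dense subset of $\P^g$, and $\dim(N\cap Y_{\bar K})=2g$.

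Let $I$ be the ideal of the scheme theoretic closure of $Y_K$ in $Y_R$. This closure is flat and projective over $R$. Its special fibre is a closed subscheme of dimension at least $2g$ of the integral $2g$-dimensional scheme $Y$, hence equals $Y$. By flatness $I/\pi I=0$, and so $I=0$. Therefore $Y_R$ is flat with smooth connected special fibre. It is then smooth, with geometrically irreducible fibres of dimension $2g$.
\end{proof}

We now prove 2). As a moduli space of simple twisted sheaves on a K3 surface, $Y_{\bar K}$ carries Mukai's symplectic form $\sigma$ (\cite{Mu84}, \cite[\S3]{Yo06}). Pull-back by the generically \'etale rational map $(X')^g\dashrightarrow Y$ embeds $H^0(Y,\Omega^i_Y)$ in the space of $i$-forms on $(X')^g$ invariant under permutations. This space is zero for $i$ odd, and has dimension $1$ for even $i\le 2g$. By semicontinuity, the algebra of global forms on $Y_{\bar K}$ is generated by $\sigma$. By \cite[Prop.~A.1]{HN11}, $Y_{\bar K}$ is hyperk\"ahler.

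\subsection{The determinant map and its reduction}
Set $a=(p-1)/2$. A module $\sM\in N$ has degree $1+p(g-1)$ on its support, and $L$ has degree $2g-2$ there. So $\det\sM\otimes L^{-a}$ has degree $g$. For general $\sM$ it has a unique effective divisor $Z$, and we set
$$\varphi(\sM)=Z,\qquad \det\sM\simeq L^{a}\otimes\sO(Z).$$
Applied to the geometric generic point, this defines a rational map $\varphi:Y_K\dashrightarrow X_K^{[g]}$ over $K$. As in \ref{ss:moduli}, $X_K^{[g]}$ is birational to the relative $\Pic^g$ of the smooth members of $|L|$. Twisting $\sM$ by a line bundle twists its determinant by the $p$-th power of that bundle. Hence $\varphi$ is dominant of degree $p^{2g}$.

It remains to compute $\bar\varphi$. Let $y=[\sG]\in U(k)$ be general. Then $\varphi$ extends to a morphism $Y_R\to X_R^{[g]}$ near $y$, and $\det\sG=\sO_{C'}(Z')$ with $Z'$ reduced and $h^0(\sO_{C'}(Z'))=1$.

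The lifts of $y$ to $Y_R(R)$ are Zariski dense in $Y_K$. Choose one whose generic point lies in $N$ and in the locus where $\varphi$ is given by the formula above. After enlarging $R$, it is represented by a flat module $\sM$ with special fibre $F_*\sG$. The support of $\sM$ is the closure $\sC\in|L|$ of a smooth curve $\sC_K$. Its special fibre has support $C$ and class $q\ell$, so $\sC_k=qC$. Let $Z=\varphi(\sM_K)\subset\sC_K$. The flat limit of $Z$ is $\bar\varphi(y)$. We denote by $\bar Z$ the associated divisor on $C$.

On a smooth curve, a class in the Grothendieck group $G_0$ of coherent sheaves is determined by its rank and determinant. Hence
\begin{align}
[\sM_K]&=[L^a|_{\sC_K}]+(p-1)[\sO_{\sC_K}]+[\sO_Z]&&\text{in }G_0(\sC_K),\label{eq:generic}\\
[F_*\sG]&=q[F_*\sO_{C'}]+[\sO_{F(Z')}]&&\text{in }G_0(C).\label{eq:special}
\end{align}
The second equation is the push-forward of $[\sG]=q[\sO_{C'}]+[\sO_{Z'}]$.

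There is a specialization homomorphism $G_0(\sC_K)\to G_0(\sC_k)=G_0(C)$, which sends the generic fibre of an $R$-flat sheaf to its special fibre (cf. \cite[\S20.3]{Fu98}). We apply it to \eqref{eq:generic} and take determinants on $C$. In situation (a) we have $\sC_k=C$ and $L|_C=\omega_C$. In situation (b) the bundles $L|_C$, $\sO_X(C)|_C$ and $\omega_C$ are all trivial. In both cases we obtain
$$\det F_*\sG\simeq\omega_C^{\otimes qa}\otimes\sO_C(\bar Z).$$
On the other hand, \eqref{eq:special} and \eqref{eq:det} give
$$\det F_*\sG\simeq\omega_C^{\otimes qa}\otimes\sO_C(F(Z')).$$
So $\bar Z$ is linearly equivalent to $F(Z')$. The pair $(C,F(Z'))$ is the Frobenius twist of $(C',Z')$, so $h^0(\sO_C(F(Z')))=1$. Therefore $\bar Z=F(Z')$. As this divisor is reduced, $\bar\varphi(y)=F(Z')=F(b(y))$.

The rational maps $\bar\varphi$ and $F\circ b$ agree on a dense set of $k$-points, so they are equal. This proves 1), and completes the proof of Theorem~\ref{thm:moduli}.\qed

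\section{Lifting the Frobenius of elliptic K3 surfaces}\label{sec:elliptic}

\begin{theorem}\label{thm:elliptic}
Let $X$ have an elliptic fibration with fibre class $f$, and let $X_R$ be a model to which $f$ extends. For every $n\ge1$, after enlarging $R$, there are models $X_{m,R}$ of $X^{(-m)}$, for $1\le m\le n$, and dominant rational maps of K3 surfaces
$$X_{n,K}\dashrightarrow\cdots\dashrightarrow X_{1,K}\dashrightarrow X_K,$$
each of degree $p^2$ and with reduction $F$. In particular, their composition has reduction $F^n$.
\end{theorem}

By \cite[App.~A]{LO15}, a primitive sublattice of $\Pic(X)$ of rank at most $10$ which contains an ample class extends to some model. So $X_R$ exists, and Theorem~\ref{IntroThm1} follows.

\begin{proof}
Let $L$ be the extension of $f$. Since $H^1(X,L_k)=0$, the sections of $L_k$ lift, and they define a morphism $h:X_R\to\P^1_R$. Thus we are in situation (b) with $q=1$. By Theorem~\ref{thm:moduli} and induction, it suffices to prove the following claim: if $(X_R,h)$ is in situation (b), then $h\circ\varphi$ extends to a morphism $h_Y:Y_R\to\P^1_R$, and $(Y_R,h_Y)$ is again in situation (b).

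At the generic point, $h\circ\varphi$ sends a module to the point of $\P^1$ below its support. Let $\Gamma\subset Y_R\times_R\P^1_R$ be the closure of its graph, and let $(y,s)$ be a geometric point of $\Gamma$. Choose a discrete valuation ring mapping to $\Gamma$, with generic point dominant and closed point above $(y,s)$. After an extension of this ring, the map to $Y_R$ is induced by a flat family of stable modules, by Langton's theorem and the separatedness of $M$. The generic member lies on a fibre of $h$. By flatness, the module $y$ is supported on $h^{-1}(s)$.

So $y$ determines $s$. The proper birational morphism $\Gamma\to Y_R$ is therefore finite, and it is an isomorphism because $Y_R$ is normal. This gives $h_Y$.

The general fibre of $h_Y$ over $\bar K$ is a fibre of $N$, hence a smooth connected curve of genus one. On the special fibre $X'$ we have $h_{Y,k}=h_k\circ F$. This is the twisted elliptic fibration of $X'$, followed by a purely inseparable map of degree $pq$. The claim follows.
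\end{proof}

\begin{remarks}\label{rmk:final}
1) The class of a fibre of $X_{1,\bar K}$ is primitive, and it specializes to $pf'$. So $pf'$ extends to $X_{1,R}$, while $f'$ does not. Let $\hat\Sigma(X',L)$ denote Deligne's hypersurface of deformations to which $L$ extends, as in \cite{EO15}. Then the source of our lift lies on $\hat\Sigma(X',pf')$ but not on $\hat\Sigma(X',f')$. This is how the lift avoids the obstruction for morphisms: the indeterminacy in the special fibre allows the pull-back of a fibre to be a single fibre in characteristic $0$, although $F^*f=pf'$.

\medskip

2) A very general K3 surface in characteristic $0$ is expected to have no dominant rational self-map of degree greater than one (\cite{Ded09}). It is natural to expect likewise that it is not dominated by another K3 surface. For the models of Picard number one of \cite{EO15}, Theorems~\ref{IntroThm2} and \ref{IntroThm3} are then the appropriate substitutes for Theorem~\ref{IntroThm1}. We do not know whether a K3 surface whose Frobenius lifts to a rational map of K3 surfaces must have a genus one fibration.

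\medskip

3) For a K3 surface over $\F_{p^n}$, the morphism $F^n$ is an endomorphism. Theorem~\ref{thm:elliptic} lifts it to a map between two models of the same surface. We do not know for which K3 surfaces the two models can be taken to be equal.
\end{remarks}

\end{document}
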